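\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}

\title[Non-convex $(2+1)$-dimensional growth]{Non-convex $(2+1)$-dimensional growth
processes with power-law fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

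\begin{abstract}
We study a class of $(2+1)$-dimensional growth processes. At each step a geometric
number of particles is deposited on every site, and each height is then replaced by a
function of the neighbouring heights. This function is the maximum, except that with
probability $q$ it is an arbitrary monotone local rule, describing for instance
evaporation or relaxation. For $q>0$ the dynamics is in general not convex, and the
height is neither a last passage time nor the free energy of a polymer.

For $q$ below an explicit threshold we prove that the evolution commutes with taking
the maximum of two interfaces, up to an error whose mean is at most $1/2$ at all times.
It follows that the speed of growth is a convex function of the slope. We then prove
that, at every slope where the speed is twice differentiable, hence at almost every
slope, the height variance exceeds $t^{2\beta}$ at some time $s\le t$, for a fixed
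$\beta>0$ and all large $t$. Stationary states at these slopes, if they exist, are
polynomially rough. This establishes the power-law growth predicted for the isotropic
KPZ class, for a family of models that contains all sufficiently rare monotone
perturbations of the maximum rule.
\end{abstract}

\maketitle

\section{Introduction}

It is useful to begin in dimension $(1+1)$, with the recursion
\[
h_{t+1}(x)=\max\big(h_t(x)+\xi_{t,x},\,h_t(x-1)+\xi_{t,x-1}\big),\qquad x\in\Z,
\]
where the $\xi_{t,x}$ are independent geometric variables. This is the corner growth
model, whose fluctuations are of order $t^{1/3}$ \cite{Joh}. Apart from its exact
solvability, it has a simple structural feature known as the \emph{envelope property}:
the evolution of the maximum of two interfaces is the maximum of their evolutions.
Consequently the height is a maximum over paths, the speed of growth is convex in the
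slope, and one can reason about geodesics. The envelope property makes sense in any
dimension \cite{Sep,Rez}, but it is fragile. It is lost as soon as the maximum is
replaced, however rarely, by a generic monotone function.

In dimension $(2+1)$ two kinds of behaviour are expected. Toninelli \cite{Ton} proved
that a driven dynamics of lozenge tilings with long jumps, which extends that of
Borodin and Ferrari \cite{BF}, preserves the dimer Gibbs measures. Its height variance
is $O(\log t)$ \cite{Ton,CFT}. He contrasts this model with the ``single-flip''
dynamics, in which cubes are added and removed one at a time. There, simulations give
fluctuations of order $t^{0.24}$ \cite{FT}. Such an exponent is believed to be
universal, so it should not depend on the presence of a variational formula for the
height.

The purpose of this work is to prove power-law fluctuations in dimension $(2+1)$ for
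models that have no such formula. We consider the recursion
\[
h_{t+1}(x)=\Phi_{t,x}\big((h_t(x+e)+\xi_{t,x+e})_{e\in\cN}\big),\qquad x\in\Z^2,
\]
where $\cN\subset\Z^2$ is finite and the rules $\Phi_{t,x}$ are i.i.d. A rule equals
the maximum with probability at least $1-q$. Otherwise it may be any monotone function
that commutes with constants, stays within $K$ of the maximum, and does not distinguish
heights lying $K$ or more below the maximum. No convexity or symmetry is assumed. The
parameter $q$ is small but fixed, so the exceptional rule acts at a positive density of
space-time points and its effect on the height is in general of order $t$.

Our first result, Theorem \ref{th:envelope}, is that the envelope property survives up
to an error that is bounded in mean, uniformly in time and in the initial data. Our
second result, Theorem \ref{th:fluct}, is that at almost every slope
\[
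\max_{s\le t}\Var h_s(0)\ge t^{2\beta}\qquad\text{for all large }t,
\]
with $\beta>0$. In particular no stationary state at these slopes can resemble a
massless Gaussian field (Corollary \ref{cor:rough}).

A few words on the proofs. The envelope property can fail only where two interfaces
cross. At such a place a bounded change of the noise makes the two interfaces merge. If
the place matters for the final height, then a deposit of comparable probability turns
it into a \emph{cut point}, a point which alone determines the final height. A merging
at a cut point can happen only once, and this bounds the total error. The comparison
between ``mattering'' and being a cut point is itself an instance of the envelope
property, for a shorter time, so the argument closes by induction.

Cut points then play the role of a geodesic. Suppose that the variance is small. Then
the environment seen from a cut point has a density with a small $L^2$ norm; this is
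where the dimension enters. On a positive fraction of scales, this density can be used
in a second moment argument to \emph{hold} any height gain for a long time, with a
probability bounded below. Waiting for two gains in a row and then holding them doubles
the gain each time the scale is multiplied by a constant. A polynomial gain results,
contradicting the assumption.

The limitations should be stated as well. Our exponent $\beta$ is extremely small. The
variance bound holds at some time in $[0,t]$, and we do not prove it at every large
time. Finally, the single-flip dynamics with evaporation is \emph{not} covered; see
Remark \ref{rem:open}.

\subsection{Isotropic growth and earlier lower bounds}

Wolf \cite{Wolf} predicted that the universality class in dimension $(2+1)$ is decided
by the Hessian of the speed $V$, as a function of the slope; see \cite[Sec.~1.1]{Ton}
and \cite[Sec.~2]{ICM}. A saddle gives the anisotropic KPZ class, with logarithmic
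fluctuations. A definite Hessian gives the isotropic class, where fluctuations should
grow like a power of time and stationary states should be rough like a power of the
distance. The anisotropic class is by now much studied \cite{BF,Ton,CFT,CET}. For the
isotropic one, the scarcity of tractable examples is noted again in \cite{CGT}.

The published lower bounds known to us for such models concern passage times and
polymers. In the plane, logarithmic and, under a curvature condition, polynomial bounds
go back to Newman and Piza \cite{NP}; see also \cite{BC}. In higher dimension, Zhang
\cite{Zh} and Nakajima \cite{Na1,Na2} proved that shape fluctuations and non-random
fluctuations of first passage percolation diverge, at logarithmic or slower rates. For
general monotone recursions there are upper bounds \cite{Ch} and laws of large numbers
\cite{GZ}. The subject of the present paper is the case $q>0$, in which the path
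representation behind all these lower bounds is absent.

We borrow several ideas. Bounding the variance from below by a sum of squared
influences is due to Wehr and Aizenman \cite{WA} and to \cite{NP}. The use of curvature
to confine optimal paths is from \cite{NP}, and the control of non-random by random
fluctuations follows Alexander \cite{Al}. The local modification in Section
\ref{sec:cut} is in the spirit of Aizenman and Grimmett \cite{AG}. Section
\ref{sec:scales} uses a version of Pliss' lemma \cite{Pl} and an entropy argument close
to the local repetition lemma of \cite{FKT}. The second moment computation of Section
\ref{sec:gain} is of the type used for capacity estimates \cite{Ly}.

\section{The growth process and the envelope property}

\subsection{Configuration space}

A \emph{profile} is a function $g:\Z^2\to\Z\cup\{-\infty\}$. It is \emph{finite} if it
never equals $-\infty$. We write $u\vee u'$ and $u\wedge u'$ for the pointwise maximum
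and minimum, $\one_y$ for the indicator function of the site $y$, and $\delta_y$ for
the profile equal to $0$ at $y$ and to $-\infty$ elsewhere. The flat profile of slope
$\rho\in\R^2$ is $g^\rho(x)=\lfloor\rho\cdot x\rfloor$. Throughout, $|x|$ is the
maximum norm.

\subsection{Local rules}

Fix a finite non-empty set $\cN\subset\Z^2$ and an integer $K\ge1$.

\begin{definition}
A \emph{rule} is a map $\varphi:(\Z\cup\{-\infty\})^{\cN}\to\Z\cup\{-\infty\}$ such
that
\begin{itemize}
\item[(R1)] $\varphi$ is non-decreasing and $\varphi(u+c)=\varphi(u)+c$ for $c\in\Z$;
\item[(R2)] $\max u-K\le\varphi(u)\le\max u+K$;
\item[(R3)] $\varphi(u)=\varphi\big(u\vee(\max u-K)\big)$.
\end{itemize}
\end{definition}

There are finitely many rules, and $\max$ is one of them. If $\psi$ satisfies (R1) and
$\psi(0)=0$, then $u\mapsto\psi(u\vee(\max u-K))$ is a rule.

\subsection{Definition of the dynamics and the envelope property}

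The environment is an i.i.d.\ family $\omega=(\xi_{t,x},\Phi_{t,x})_{t\in\Z,x\in\Z^2}$.
Here $\P(\xi_{t,x}\ge j)=r^j$ for $j=0,1,2,\dots$ and a fixed $r\in(0,1)$, while
$\Phi_{t,x}$ is a random rule independent of $\xi_{t,x}$. We write $\omega_t$ for the
variables with time index $t$. The evolution is
\begin{equation}\label{eq:dyn}
h_{t+1}(x)=\Phi_{t,x}\big((h_t(x+e)+\xi_{t,x+e})_{e\in\cN}\big).
\end{equation}
In the whole paper we assume
\begin{equation}\label{eq:q}
q:=\P(\Phi_{t,x}\ne\max)\le\frac{r^{8K+1}}{24K^3},
\qquad\text{and we set}\qquad\kappa:=\frac{r^3}4 .
\end{equation}

Let $S_{s,t}g$ be the solution at time $t$ started from $g$ at time $s$. The map
$S_{s,t}$ is non-decreasing and commutes with integer constants. The value
$S_{s,t}g(x)$ depends only on $g$ and on $\omega_s,\dots,\omega_{t-1}$ within distance
$\ell_0(t-s)$ of $x$, where $\ell_0=1\vee\max_{e\in\cN}|e|$. Put
$W(y,s;x,t)=S_{s,t}\delta_y(x)$. By monotonicity,
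\begin{equation}\label{eq:source}
S_{s,t}g(x)\ge\max_y\,[g(y)+W(y,s;x,t)].
\end{equation}
For $q=0$ this is an identity.

\begin{theorem}\label{th:envelope}
For all profiles $u,u'$, all $s<t$ and all $x$, writing $S=S_{s,t}$,
\begin{equation}\label{eq:env}
\E\big[S(u\vee u')(x)-Su(x)\vee Su'(x)\big]\le\tfrac12\,\P\big(Su(x)=Su'(x)>-\infty\big).
\end{equation}
Moreover, for every finite profile $g$, equality holds in \eqref{eq:source} with
probability at least $\kappa$.
\end{theorem}

The difference on the left of \eqref{eq:env} is non-negative. It is read as $0$ when
both terms are $-\infty$. Theorem \ref{th:envelope} is proven in Section
\ref{sec:cut}.

\section{Interface speed and fluctuations}

For $\rho\in\R^2$ let $h_t=h_t^\rho=S_{0,t}g^\rho$. Given a function $V$ on $\R^2$, call
$\rho$ \emph{regular} if there are $a\in\R^2$ and $C<\infty$ with
\begin{equation}\label{eq:regular}
V(\rho')\le V(\rho)+a\cdot(\rho'-\rho)+C|\rho'-\rho|^2
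\qquad\text{for all $\rho'$ near $\rho$.}
\end{equation}
Points of twice differentiability are regular. By Alexandrov's theorem
\cite[Sec.~6.4]{EG}, a finite convex function has a second order Taylor expansion at
almost every point, so almost every point is regular for it.

\begin{theorem}\label{th:fluct}
The speed $V(\rho)=\lim_{t\to\infty}t^{-1}\E h_t^\rho(0)$ exists and is a finite convex
function of $\rho$. There is $\beta>0$, depending only on $r$, such that for every
regular slope $\rho$ and all large $t$,
\begin{equation}\label{eq:main}
\max_{s\le t}\Var h^\rho_s(0)\ge t^{2\beta}.
\end{equation}
\end{theorem}

Call a law $\mu$ on finite profiles \emph{stationary} if, for the process started from
$\mu$ independently of the environment, the law of $h_t-h_t(0)$ does not depend on $t$.

\begin{corollary}\label{cor:rough}
If $\mu$ is stationary and $\rho$ is regular, then for all large $R$
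\[
\int\mu(dg)\,\max_{|x|\le R}\big(g(x)-g(0)-\rho\cdot x\big)^2\ge R^{\beta}.
\]
\end{corollary}

For a lattice massless Gaussian field of slope $\rho$, the left side is of order
$\log^2R$. Theorem \ref{th:fluct} and the corollary are proven in Section
\ref{sec:final}.

\subsection{Examples}

For $\cN=\{0,(\pm1,0),(0,\pm1)\}$ and $q=0$, \eqref{eq:dyn} is a discrete polynuclear
growth model. One may add relaxation to the lowest neighbour,
$\varphi(u)=\min u\vee(\max u-K)$, or evaporation of weakly supported particles, where
$\varphi(u)=\max u-1$ unless at least two neighbours attain the maximum, in which case
$\varphi(u)=\max u$. Neither rule is convex or commutes with $\vee$.

For $\cN=\{0,(-1,0),(0,-1)\}$ and $q=0$ one obtains the totally asymmetric single-flip
dynamics in discrete time, where a cube whose three supports are in place is added with
probability $1-r$ at each step. Indeed $h_t(x)+t$ is then the time at which the cube
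$(x_1,x_2,t-x_1-x_2)$ becomes addable. For $q>0$, a fraction of the cubes wait for an
additional time that depends on the ages of their supports.

\begin{remark}\label{rem:open}
The proof uses that one deposit, of exponentially small probability, can raise a site
by any amount. The single-flip dynamics with evaporation has no such mechanism at a
cost independent of the evaporation rate, and \eqref{eq:main} is not proven for it
here. We also do not know whether \eqref{eq:q} can be removed, assuming instead that
$V$ is strictly convex.
\end{remark}

\section{Cut points}\label{sec:cut}

By translation invariance we fix a target point $(0,n)$. For $s\le n$ put
\[
F_s(g)=S_{s,n}g(0)+\xi_{n,0}.
\]
The last term cancels in \eqref{eq:env}; it is there so that $s=n$ needs no separate
treatment. A site $y$ is \emph{relevant} at time $s$ if $F_s(\delta_y)>-\infty$. By
(R2), the relevant sites form a finite deterministic set, and $F_s(g)$ depends on $g$
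only through them. Below, $y$ always denotes a relevant site with $g(y)>-\infty$.

\begin{definition}
The site $y$ is a \emph{cut point} of $g$ at time $s$ if $\xi_{s,y}\ge1$ and
\[
F_s(g-\one_y)=F_s(g(y)-1+\delta_y).
\]
\end{definition}

Since $g(y)+\delta_y\le g\le(g-\one_y)+1$, at a cut point we have
\begin{equation}\label{eq:cut}
F_s(g)=F_s(g(y)+\delta_y)=F_s(g-\one_y)+1 .
\end{equation}
There is at most one cut point. Indeed, if $y'\ne y$ were another one, then
$g-\one_y\ge g(y')+\delta_{y'}$ would give $F_s(g-\one_y)\ge F_s(g)$.

To measure how far $y$ is from being a cut point, let $G(m)$ be the value taken by
$F_s(g)$ when $g(y)+\xi_{s,y}$ is replaced by $m\in\Z\cup\{-\infty\}$. Set
\[
A=G(-\infty),\qquad Y=F_s(\delta_y)-\xi_{s,y},\qquad
\Gamma=(A-Y-g(y))_+,\qquad I_s(g,y)=\E\,r^{\Gamma}.
\]
The variables $G,A,Y,\Gamma$ are independent of $\xi_{s,y}$. The function $G$ has
increments in $\{0,1\}$, and $G(m)\ge A\vee(m+Y)$. By monotonicity,
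\begin{equation}\label{eq:harnack}
g-l\le g'\le g+l\quad\Longrightarrow\quad I_s(g',y)\le r^{-2l}I_s(g,y).
\end{equation}

Let $(\mathrm E_s)$ be the statement that, for all profiles $u,u'$,
\[
\E\big[F_s(u\vee u')-F_s(u)\vee F_s(u')\big]\le\tfrac12\P\big(F_s(u)=F_s(u')>-\infty\big).
\]

\begin{lemma}\label{le:one}
Assume $(\mathrm E_s)$. Then for every profile $g$ and integer $l\ge1$,
\begin{align}
\P(y\text{ is a cut point of $g$ at time }s)&\ge\tfrac r2\,I_s(g,y),\label{eq:lower}\\
\E\big[F_s(g)-F_s(g-l\one_y)\big]&\le(l+1)\,I_s(g,y).\label{eq:upper}
\end{align}
\end{lemma}

\begin{proof}
Write $I=I_s(g,y)$, $\xi=\xi_{s,y}$ and $\Lambda(m)=G(m)-A\vee(m+Y)\ge0$. Apply
$(\mathrm E_s)$ with $u'=g(y)+\delta_y$ and with $u$ equal to $g$ except that
$u(y)=-\infty$. The right side is $\frac12\P(g(y)+\xi+Y=A)\le\frac12(1-r)I$. Therefore
\begin{equation}\label{eq:Lambda}
\sum_{j\ge0}r^j\,\E\Lambda(g(y)+j)\le I/2 .
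\end{equation}
As $\Lambda$ is integer valued, this gives
$\E[r^\Gamma;\Lambda(g(y)+\Gamma)=0]\ge I/2$. On the event
$\Lambda(g(y)+\Gamma)=0$ we have $G(m)=m+Y$ at $m=g(y)+\Gamma$, hence at all larger
$m$. If in addition $\xi\ge\Gamma+1$, then $y$ is a cut point. This proves
\eqref{eq:lower}.

The difference in \eqref{eq:upper} is $G(g(y)+\xi)-G(g(y)+\xi-l)$, and it is at most
$l$. If $\xi<\Gamma$, it is also at most $G(g(y)+\xi)-A=\Lambda(g(y)+\xi)$. Now use
$\P(\xi\ge\Gamma)=I$ and \eqref{eq:Lambda}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:env}]
The statement $(\mathrm E_n)$ is trivial. We assume $(\mathrm E_t)$ for $s<t\le n$ and
prove $(\mathrm E_s)$. We may suppose $F_s(u\vee u')>-\infty$, which is a deterministic
condition. Let $u_t=S_{s,t}u$, $u'_t=S_{s,t}u'$, and
\[
a_t=F_t(u_t\vee u_t'),\qquad b_t=F_t(u_t\wedge u_t'),\qquad s\le t\le n .
\]
By monotonicity $a_t$ is non-increasing, $b_t$ is non-decreasing, and $b_t\le a_t$. We
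must show
\begin{equation}\label{eq:goal}
\E[a_s-a_n]\le\tfrac12\P(a_n=b_n).
\end{equation}

Fix $t\in[s,n)$. Let $U=u_t+\xi_{t,\cdot}$, $U'=u'_t+\xi_{t,\cdot}$ and
\[
m(y)=\max_{e\in\cN}\,(U\vee U')(y+e),\qquad \mathcal I_y=I_{t+1}(m,y).
\]
Here $y$ runs over the sites relevant at time $t+1$ with $m(y)>-\infty$, and
$\mathcal I_y$ is a function of $u_t,u'_t,\xi_{t,\cdot}$. Call $y$ a \emph{crossing} if
there are $e,e'\in\cN$ with
\begin{equation}\label{eq:crossing}
U(y+e)>U'(y+e)\vee(m(y)-K),\qquad U'(y+e')>U(y+e')\vee(m(y)-K).
\end{equation}
Call $y$ a \emph{merging} if $U$ and $U'$ both attain the value $m(y)$ on $y+\cN$, but
$U\wedge U'$ does not.

\smallskip\noindent\emph{Step 1: errors occur only at crossings.}
Let $g^+=S_{t,t+1}(u_t\vee u_t')$ and $g=u_{t+1}\vee u'_{t+1}$. Then $g\le g^+$, both
are within $K$ of $m$, and $a_t-a_{t+1}=F_{t+1}(g^+)-F_{t+1}(g)$. We have
$g^+(y)=g(y)$ if $\Phi_{t,y}=\max$. The same holds if $y$ is not a crossing. Indeed, if
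for instance no $e$ satisfies the first inequality in \eqref{eq:crossing}, then
$U\vee U'$ and $U'$ have the same maximum on $y+\cN$ and agree after truncation from
below at $m(y)-K$, so (R3) applies.

Change $g^+$ into $g$ one site at a time. Each change has size at most $2K$, and each
intermediate profile is within $K$ of $m$. These profiles are independent of $F_{t+1}$.
By \eqref{eq:upper} and \eqref{eq:harnack}, and since $\Phi_{t,y}$ is independent of
$u_t,u_t',\xi_{t,\cdot}$,
\begin{equation}\label{eq:step1}
\E[a_t-a_{t+1}]\le q\,(2K+1)\,r^{-2K}\sum_y\E[\mathcal I_y;\ y\text{ is a crossing}].
\end{equation}

\smallskip\noindent\emph{Step 2: from crossings to mergings.}
Condition on $u_t,u'_t$. At a crossing $y$, choose $e,e'$ as in \eqref{eq:crossing} by
a fixed rule; they are distinct. Increase $\xi_{t,y+e}$ and $\xi_{t,y+e'}$ so that
$U(y+e)$ and $U'(y+e')$ both become equal to the old value of $m(y)$ plus one. Each
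increase lies in $\{1,\dots,K\}$, and afterwards $y$ is a merging. In the new
configuration, $y+e$ and $y+e'$ are the unique maximizers of $U$ and $U'$ on $y+\cN$.
So the map is at most $K^2$-to-one. It multiplies probabilities by at least $r^{2K}$.
It changes the profile $m$ by at most $K$, so by \eqref{eq:harnack} it multiplies
$\mathcal I_y$ by at least $r^{2K}$. Hence
\begin{equation}\label{eq:step2}
\E[\mathcal I_y;\ y\text{ is a crossing}]\le K^2r^{-4K}\,\E[\mathcal I_y;\ y\text{ is a merging}].
\end{equation}

\smallskip\noindent\emph{Step 3: a merging at a cut point occurs at most once.}
Let $\mathcal M_{t,y}$ be the event that $y$ is a merging, $\Phi_{t,y}=\max$, and $y$ is
a cut point of $g$ at time $t+1$. By \eqref{eq:lower} and \eqref{eq:harnack},
\begin{equation}\label{eq:step3}
\P(\mathcal M_{t,y})\ge(1-q)\,\tfrac r2\,r^{2K}\,\E[\mathcal I_y;\ y\text{ is a merging}].
\end{equation}
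On $\mathcal M_{t,y}$ we have $u_{t+1}(y)=u'_{t+1}(y)=g(y)$. So by \eqref{eq:cut},
\[
b_{t+1}\ge F_{t+1}(g(y)+\delta_y)=a_{t+1}.
\]
Also $S_{t,t+1}(u_t\wedge u_t')\le g-\one_y$, which gives $b_t\le a_{t+1}-1<a_t$. Thus
$t+1$ is the first time at which $a=b$. As cut points are unique, the events
$\mathcal M_{t,y}$ are disjoint over all $(t,y)$, and they are contained in
$\{a_n=b_n\}$.

Summing \eqref{eq:step1}--\eqref{eq:step3} over $t$ and $y$, and using $q\le1/2$,
\[
\E[a_s-a_n]\le\frac{2q(2K+1)K^2}{(1-q)\,r^{8K+1}}\,\P(a_n=b_n)
\le\frac{12K^3q}{r^{8K+1}}\,\P(a_n=b_n).
\]
By \eqref{eq:q} this implies \eqref{eq:goal}.
\end{proof}

By \eqref{eq:cut}, the next lemma contains the remaining claim of Theorem
\ref{th:envelope}.

\begin{lemma}\label{le:exist}
A finite profile $g$ has a cut point at time $s$ with probability at least $\kappa$.
\end{lemma}

\begin{proof}
We have $F_s(g+1)-F_s(g)=1$. Change $g+1$ into $g$ one relevant site at a time. By
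\eqref{eq:upper} and \eqref{eq:harnack}, $1\le2r^{-2}\sum_yI_s(g,y)$. Now use
\eqref{eq:lower} and the uniqueness of the cut point.
\end{proof}

\section{The environment seen from a cut point}\label{sec:seen}

In Sections \ref{sec:seen}--\ref{sec:gain} we fix a regular slope $\rho$ and write
$V=V(\rho)$. The existence of $V$ is proven in Appendix \ref{app}. Constants $c,C>0$
may depend on the model and on $\rho$, but not on $N$.

\subsection{Looking backward in time}

For $z=(y,s)$ let $\theta_z\omega=(\xi_{s+t,y+x},\Phi_{s+t,y+x})_{t<0,\,x\in\Z^2}$ be
the past as seen from $z$. For $k\ge0$ let $\cG_k=\sigma(\omega_t:-k\le t<0)$. Define
the $\cG_k$-measurable variables
\[
X_k=S_{-k,0}\,g^\rho(0)-Vk,\qquad Z_k=\max_y\,[W(y,-k;0,0)+\rho\cdot y]-Vk .
\]
Then $X_k$ has the law of $h_k(0)-Vk$. By \eqref{eq:source} and Theorem
\ref{th:envelope},
\begin{equation}\label{eq:XZ}
Z_k\le X_k+1,\qquad\P(Z_k\ge X_k)\ge\kappa .
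\end{equation}
Let $y_k$ be the lexicographically first maximizer in $Z_k$, and let
$\omega^k=\theta_{(y_k,-k)}\omega$. This environment is independent of $\cG_k$ and has
the law of $\theta_{(0,0)}\omega$. A $\cG_m$-measurable function, evaluated at
$\omega^k$, is $\cG_{k+m}$-measurable. By \eqref{eq:source},
\begin{equation}\label{eq:super}
Z_{k+m}\ge Z_k+Z_m(\omega^k),\qquad X_{k+m}\ge Z_k+X_m(\omega^k)-1 .
\end{equation}

We argue by contradiction. Let $B=2^{200}$ and let $N=B^J$ with $J$ large. Until the
end of Section \ref{sec:gain} we assume
\begin{equation}\label{eq:hyp}
\Var X_k\le\Delta^2\quad\text{for all }k\le N^3,\qquad\text{where }\Delta=N^\delta,\quad
0<\delta\le1/200 .
\end{equation}

\subsection{An $L^2$ bound}

Fix $n\in[N,N^3]$. Say that $z=(y,s)$, with $0\le s<n$, is an \emph{$n$-cut point} if
$y$ is a cut point of $h_s$ at time $s$ for the target $(0,n)$. By Lemma
\ref{le:exist}, each time $s$ carries one with probability at least $\kappa$. Put
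$H_z=h_s(y)-\rho\cdot y-Vs$. Since $g^\rho(y+x)-g^\rho(y)-g^\rho(x)\in\{0,1\}$,
\begin{equation}\label{eq:HX}
|H_z-X_s(\theta_z\omega)|\le1 .
\end{equation}

If $z'=(y',s')$ and $z=(y,s)$ are $n$-cut points with $s'<s$, then
$h_s(y)=h_{s'}(y')+W(z';z)$. Indeed, by \eqref{eq:cut} the solution started from
$h_{s'}(y')+\delta_{y'}$ at time $s'$ reaches the value $h_n(0)$ at the target. It lies
below $h$. If it were strictly below $h$ at $z$, then \eqref{eq:cut} at $z$ would bound
its final value by $h_n(0)-1$. Consequently
\begin{equation}\label{eq:chain}
Z_{s-s'}(\theta_z\omega)\ge H_z-H_{z'} .
\end{equation}

Let $\pi_z=\P(z\text{ is an $n$-cut point}\mid\omega_t,\,t<s)$ and
$D_s=\sum_y\|\pi_{(y,s)}\|_2$. By Cauchy--Schwarz, every function $F$ of the past
environment satisfies
\begin{equation}\label{eq:palm}
\sum_y\E\big[|F(\theta_{(y,s)}\omega)|;\ (y,s)\text{ is an $n$-cut point}\big]\le D_s\|F\|_2 .
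\end{equation}

\begin{lemma}\label{le:D}
We have $\sum_{s<n}D_s\le C\Delta\,n^{5/4}\log^3n$.
\end{lemma}

\begin{proof}
Write $\xi_z=\xi_{s,y}$. The variables $\phi_z=\pi_z(\xi_z-\E\xi_z)$ are centred and
orthogonal, and $\E\phi_z^2=\Var(\xi_z)\,\E\pi_z^2$. Condition on the whole environment
except $\xi_z$, and let $\chi(j)$ be the value of $h_n(0)$ when $\xi_z=j$. Since
$\operatorname{Cov}(\one_{\xi_z\ge j},\xi_z)=jr^j$, the conditional covariance of
$h_n(0)$ and $\xi_z$ is
\[
\sum_{j\ge1}jr^j\big(\chi(j)-\chi(j-1)\big).
\]
If $z$ is a cut point when $\xi_z=j$, then $j\ge1$ and $\chi(j)-\chi(j-1)=1$. So this
sum is at least the conditional probability that $z$ is a cut point. It follows that
$\E[h_n(0)\phi_z]\ge\E\pi_z^2$, and Bessel's inequality gives
\[
\sum_z\E\pi_z^2\le C\Var h_n(0)\le C\Delta^2 .
\]
By Lemma \ref{le:tube}, outside a deterministic set of $Cn^{5/2}\log^6n$ points we have
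$\E\pi_z^2\le\E\pi_z\le n^{-15}$. Only $Cn^3$ points are relevant, so these contribute
at most $1$ to $\sum_sD_s$. On the deterministic set, apply Cauchy--Schwarz.
\end{proof}

\subsection{Non-random fluctuations}

Let $d(k)=-\E X_k$. Lemma \ref{le:apriori} gives $|d(k)|\le N^{1.6}$ for $k\le N^3$,
and $|d(k)|\le C\sqrt k\log^2(k+1)$ in general. We need a better bound.

\begin{lemma}\label{le:d}
We have $N^{-1}\sum_{k<N}|d(k)|\le C\Delta^2N^{1/4}\log^3N$.
\end{lemma}

\begin{proof}
By \eqref{eq:XZ}, \eqref{eq:hyp} and Chebyshev's inequality,
\begin{equation}\label{eq:Ztyp}
\P\big(Z_k\ge-d(k)-C_1\Delta\big)\ge\kappa/2\qquad(k\le N^3),
\end{equation}
with $C_1=\sqrt{2/\kappa}$. The second inequality in \eqref{eq:super}, independence and
\eqref{eq:hyp} then give $d(k+m)\le d(k)+d(m)+C\Delta$ for $k+m\le N^3$. For
$1\le k\le N$, iterate this $\lfloor N^3/k\rfloor\ge N^2$ times and use
$|d|\le N^{1.6}$. The result is
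\begin{equation}\label{eq:dlow}
d(k)\ge-C\Delta\qquad(k\le N).
\end{equation}

For the other direction let $N\le n\le N^3$ and $1\le s<n$. At an $n$-cut point $z$ of
time $s$ we have $h_n(0)=h_s(y)+W(z;0,n)$. By \eqref{eq:XZ} and \eqref{eq:HX},
\[
X_n(\theta_{(0,n)}\omega)\le X_s(\theta_z\omega)+X_{n-s}(\theta_{(0,n)}\omega)+2 .
\]
Such a point exists with probability at least $\kappa$. Outside two events of
probability $\kappa/4$ each, the terms $X_n$ and $X_{n-s}$ are within $C\Delta$ of their
means. By \eqref{eq:palm}, outside a third such event,
$|X_s(\theta_z\omega)+d(s)|\le C\Delta D_s$. Therefore
\[
d(s)+d(n-s)\le d(n)+C\Delta(1+D_s).
\]
Put $A_n=\sum_{k=1}^nd(k)$ and sum over $s$. By Lemma \ref{le:D},
$2A_{n-1}\le(n-1)(d(n)+e_n)$ with $e_n=C\Delta^2n^{1/4}\log^3n$. Equivalently,
\[
\frac{A_{n-1}}{(n-1)n}\le\frac{A_n}{n(n+1)}+\frac{e_n}{n(n+1)} .
\]
Sum this over $N\le n\le N^3$. The last boundary term is at most $N^{-1.4}$, so
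$A_{N-1}/N\le C\Delta^2N^{1/4}\log^3N$. Together with \eqref{eq:dlow} this proves the
lemma.
\end{proof}

\section{Good scales}\label{sec:scales}

Take $n=N$. Call $s\in[0,N)$ a \emph{cut time} if it carries an $N$-cut point, denoted
$z(s)$. Let $\nu$ be the number of cut times, so that $\E\nu\ge\kappa N$. Define a
probability law on pairs $(\omega,s)$ by
\[
\Q(d\omega,s)=\one_{\{s\text{ is a cut time}\}}\,\P(d\omega)/\E\nu .
\]
By \eqref{eq:palm} and Lemma \ref{le:D}, the law of $\theta_{z(s)}\omega$ under $\Q$
has a density $f$ with respect to $\P$, and $\|f\|_2\le C\Delta N^{1/4}\log^3N$. By
\eqref{eq:HX}, \eqref{eq:palm} and Lemmas \ref{le:D} and \ref{le:d}, we also have
$\E_\Q|H_{z(s)}|\le C\Delta^2N^{1/4}\log^3N$.

Let $U_s=\lfloor H_{z(s)}\rfloor$. The Shannon entropy of an integer variable $U$
satisfies $\Ent(U)\le\log(1+\E|U|)+C$. So for large $N$,
\begin{equation}\label{eq:budget}
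\E f^2\le N^{0.52},\qquad\Ent_\Q(U_s)\le0.27\log N .
\end{equation}

Let $f_0=1$ and $f_j=\E[f\mid\cG_{B^j}]$ for $1\le j\le J$. Set $\alpha=9/10$ and
$\tau=\kappa/(100B)$, and define events in $\cG_{B^j}$ by
\begin{gather*}
\mathcal R_j=\big\{f_j\le B^{\alpha(j-i)}f_i\text{ for all }0\le i\le j\big\},\\
\mathcal H_j=\big\{Z_m\ge-1\text{ for at least $\tau B^j$ values of }m\in[1,B^j)\big\}.
\end{gather*}
The scale $B^j$ is \emph{good} if $\E[f_j;\mathcal R_j\cap\mathcal H_j]\ge1/20$.

\begin{proposition}\label{pr:good}
At least $J/20$ of the scales $B,B^2,\dots,B^J$ are good.
\end{proposition}

\begin{proof}
We write $\Q(\mathcal A)$ for the $\Q$-probability that $\theta_{z(s)}\omega\in\mathcal A$.
It suffices to show
\begin{equation}\label{eq:two}
\sum_{j=1}^J\Q(\mathcal R_j)\ge0.41J,\qquad\sum_{j=1}^J\Q(\mathcal H_j^c)\le0.29J,
\end{equation}
because then $\sum_j\Q(\mathcal R_j\cap\mathcal H_j)\ge J/10$.

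\smallskip\noindent\emph{The first inequality.}
Let $\zeta_j=\log_Bf_j-\alpha j$. The event $\mathcal R_j$ says that $\zeta_j$ is a
record minimum of $\zeta_0=0,\zeta_1,\dots,\zeta_j$. The running minimum decreases only
at records, and then by at most $\zeta_{j-1}-\zeta_j$. Hence
\[
-\zeta_J\le\alpha\sum_j\one_{\mathcal R_j}+\sum_j\big(\log_B(f_{j-1}/f_j)\big)_+ .
\]
Since $\E_\Q[f_{j-1}/f_j]\le1$, each term of the last sum has $\Q$-mean at most
$1/\log B$. By Jensen's inequality, $\E_\Q\log_Bf_J\le\log_B\E f^2\le0.52J$. Thus
\[
\alpha\sum_j\Q(\mathcal R_j)\ge\Big(\alpha-0.52-\frac1{\log B}\Big)J,
\]
which gives the claim.

\smallskip\noindent\emph{The second inequality.}
Partition $[0,N)$ into $j$-blocks of length $B^j$, and each $j$-block into sub-blocks
of length $B^{j-1}$, numbered $1,\dots,B$. Fix $\omega$ and a $j$-block. Call a pair
$(i,u)\in\{1,\dots,B\}\times\Z$ \emph{thin} if fewer than $\tau B^j$ cut times $s'$ in
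the sub-blocks before the $i$-th satisfy $U_{s'}\le u$. A cut time $s$ in sub-block $i$
is \emph{$j$-bad} if $(i,U_s)$ is thin. If $s$ is not $j$-bad, then
$\theta_{z(s)}\omega\in\mathcal H_j$ by \eqref{eq:chain}. It remains to bound
$\sum_j\Q(s\text{ is $j$-bad})$.

We claim that $U_s$ usually reveals the sub-block of a bad time. Let $\hat\imath(u)$ be
the largest $i$ for which $(i,u)$ is thin; note that $(1,u)$ is always thin. If $s$ is
bad and lies in sub-block $i$, then $\hat\imath(U_s)\ge i$. Suppose
$\hat\imath(U_s)=i'>i$. Then $s$ belongs to the union, over all $u$ with $(i',u)$ thin,
of the sets
\[
\{\text{cut times $s'$ before sub-block $i'$ with }U_{s'}\le u\}.
\]
These sets are nested, so their union has fewer than $\tau B^j$ elements. Summing over
$i'$ and over all $j$-blocks, at most $B\tau N$ cut times are $j$-bad and have their
sub-block guessed wrongly by $\hat\imath$. Their $\Q$-probability is at most
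$B\tau/\kappa=1/100$.

By Fano's inequality, the entropy of the sub-block of $s$, given $\omega$, $U_s$ and
the $j$-block of $s$, is at most
\[
\log2+\big(1.01-\Q(s\text{ is $j$-bad})\big)\log B .
\]
By the chain rule, the sum of these entropies over $j$ is $\Ent_\Q(s\mid\omega,U_s)$.
On the other hand, $s$ is uniform among the cut times given $\omega$. By convexity of
$x\log x$,
\[
\Ent_\Q(s\mid\omega,U_s)\ge\frac{\E[\nu\log\nu]}{\E\nu}-\Ent_\Q(U_s)
\ge\log(\kappa N)-0.27\log N .
\]
Since $\log N=J\log B$ and $\log B=200\log2$, we conclude that
\[
\sum_j\Q(s\text{ is $j$-bad})\le(0.27+0.01+0.005)J+C\le0.29J .\qedhere
\]
\end{proof}

\section{Amplification of a gain}\label{sec:gain}

For a level $\lambda\in\R$ let
\[
M_\lambda(n,\ell)=\#\{k\in[n,n+\ell):Z_k\ge\lambda\}.
\]
Let $\ell\ge1$ be an integer, $x\in\R$ and $p\in(0,1]$. We call the triple $(\ell,x,p)$
\emph{admissible} if
\[
\E[M_{\lambda+x}(n,5\ell)\mid\cG_n]\ge p\,\E[M_\lambda(n,\ell)\mid\cG_n]
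\qquad\text{for all }n\ge0,\ \lambda\in\R .
\]
Informally, the gain $x$ is available on scale $\ell$ with probability $p$. By (R2) the
variable $Z_1$ is unbounded above, so $p_0:=\P(Z_1\ge4)>0$. By \eqref{eq:super}, the
triple $(1,4,p_0)$ is admissible.

The next proposition says that, on passing to a much larger good scale, the probability
$p$ is reset to a constant.

\begin{proposition}\label{pr:amp}
Let $(\ell,x,p)$ be admissible, let $R=\lceil30/p\rceil$, and let $L=B^j\ge R^{11}\ell$
be a good scale. Then, with $c_1=1/(19200B)$, for all $n$ and $\lambda$,
\begin{equation}\label{eq:amp}
\P\big(M_{\lambda+x-1}(n,3L)\ge\tau L\mid\cG_n\big)\ge\frac{c_1}L\,\E[M_\lambda(n,L)\mid\cG_n].
\end{equation}
Moreover, $(L,2x-2,p_1)$ is admissible, where $p_1=(\tau c_1)^2/3$.
\end{proposition}

\begin{proof}
Until the last step, all probabilities and expectations are conditional on $\cG_n$.
Call $k$ a \emph{candidate} if $Z_k\ge\lambda+x$.

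\smallskip\noindent\emph{Step 1: spreading out the candidates.}
Cover $[n,n+L)$ by $\lceil L/(R\ell)\rceil$ consecutive blocks $[n',n'+R\ell)$. Fix a
block, and let $T$ be the number of candidates in $[n',n'+2R\ell)$. For $0\le i<R$ put
$n_i=n'+i\ell$, and let $E_i\in\cG_{n_i}$ be the event that $[n',n_i)$ contains fewer
than $\ell$ candidates. Then
\begin{gather*}
\sum_i\one_{E_i}M_{\lambda+x}(n_i,5\ell)\le5\,(T\wedge6\ell)\le30\,(T\wedge\ell),\\
\sum_i\one_{E_i^c}M_\lambda(n_i,\ell)\le R\ell\,\one_{T\ge\ell}\le R\,(T\wedge\ell).
\end{gather*}
Applying admissibility at the times $n_i$, we obtain
\[
\E M_\lambda(n',R\ell)\le(30/p+R)\,\E[T\wedge\ell]\le2R\,\E[T\wedge\ell].
\]
Let each block give weight $R$ to the first $T\wedge\ell$ candidates in
$[n',n'+2R\ell)$, and let $w_k$ be the total weight received by $k$. Then $w_k$ is
$\cG_k$-measurable, it vanishes unless $k$ is a candidate in $[n,n+2L)$, and
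\begin{equation}\label{eq:mass}
\bar w:=\E\sum_kw_k\ge\tfrac12\,\E M_\lambda(n,L).
\end{equation}
Each $w_k$ is at most $2R$, and each block distributes at most $R\ell$. So for every
interval $\mathcal J$ of length $b$, surely
\begin{equation}\label{eq:spread}
\sum_{k\in\mathcal J}w_k\le\min(2Rb,\ b+3R\ell).
\end{equation}

\smallskip\noindent\emph{Step 2: holding the gain.}
Let $\psi=f_j\one_{\mathcal R_j\cap\mathcal H_j}$, so that $1/20\le\E\psi\le1$. Set
\[
\Xi=\sum_kw_k\,\psi(\omega^k).
\]
If $\Xi>0$, then $\omega^k\in\mathcal H_j$ for some candidate $k\in[n,n+2L)$. By
\eqref{eq:super}, the event in \eqref{eq:amp} then occurs. Since $\omega^k$ is
independent of $\cG_k$, we have $\E\Xi\ge\bar w/20$.

For the second moment, group the pairs $k\le k'$ according to whether $k'-k$ lies in
$\mathcal J_0=[0,B)$ or in $\mathcal J_i=[B^i,B^{i+1})$, $1\le i\le j$. For
$k'-k\in\mathcal J_i$, use
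\[
\psi(\omega^k)\le B^{\alpha(j-i)}f_i(\omega^k),
\]
which holds by the definition of $\mathcal R_j$. The product $w_kf_i(\omega^k)w_{k'}$
is $\cG_{k'}$-measurable, so the factor $\psi(\omega^{k'})$ can be replaced by its mean.
Next, sum $w_{k'}$ over $k'\in k+\mathcal J_i$ using \eqref{eq:spread}. The sum is at
most $4B^{i+1}$ if $B^{i+1}\ge R\ell$, and at most $2RB^{i+1}$ in any case. Finally
$\E[w_kf_i(\omega^k)]=\E w_k$. Since $B^{\alpha(j-i)}B^{i+1}=BL\,(B^i/L)^{1/10}$, we get
\begin{align*}
\E\,\Xi^2&\le2\bar w\,BL\Big(4\sum_{i\le j}(B^i/L)^{1/10}+2R\sum_{i:\,B^i<R\ell}(B^i/L)^{1/10}\Big)\\
&\le2\bar w\,BL\big(8+4R\,(R\ell/L)^{1/10}\big)\le24BL\,\bar w .
\end{align*}
Hence $\P(\Xi>0)\ge(\E\Xi)^2/\E\Xi^2\ge\bar w/(9600BL)$, the case $\bar w=0$ being
trivial. Now \eqref{eq:amp} follows from \eqref{eq:mass}.

\smallskip\noindent\emph{Step 3: doubling.}
By \eqref{eq:amp},
\[
\E[M_{\lambda+x-1}(n,3L)\mid\cG_n]\ge\tau c_1\,\E[M_\lambda(n,L)\mid\cG_n].
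\]
Apply this inequality again, at level $\lambda+x-1$ and at the times $n,n+L,n+2L$, and
add up. This gives
\[
3\,\E[M_{\lambda+2x-2}(n,5L)\mid\cG_n]\ge(\tau c_1)^2\,\E[M_\lambda(n,L)\mid\cG_n].\qedhere
\]
\end{proof}

\section{Speed and fluctuations}\label{sec:final}

\begin{proof}[Proof of the convexity of $V$]
The speed exists by Lemma \ref{le:apriori}. The function
\[
\hat Z(\rho)=\max_y\,[\rho\cdot y+W(y,0;0,t)]
\]
is convex, and $\hat Z(\rho)\le h_t^\rho(0)+1$. By Theorem \ref{th:envelope},
$h_t^\rho(0)\le\hat Z(\rho)$ with probability at least $\kappa$. Let
$\rho=\gamma\rho_1+(1-\gamma)\rho_2$ with $\gamma\in[0,1]$. Then, with probability at
least $\kappa$,
\[
h_t^\rho(0)\le\gamma h_t^{\rho_1}(0)+(1-\gamma)h_t^{\rho_2}(0)+1 .
\]
Divide by $t$ and let $t\to\infty$, using Lemma \ref{le:apriori}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
Let $w\ge1$ be an integer with $B^w\ge\lceil30/p_1\rceil^{11}$. It can be chosen to
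depend only on $r$. Put $\delta=1/(16000w)$. We show that \eqref{eq:hyp} is impossible
for large $J$.

Assume \eqref{eq:hyp}. Discard the good scales below $\lceil30/p_0\rceil^{11}$ and keep
every $w$-th of the others. By Proposition \ref{pr:good}, this leaves good scales
$L_1<\dots<L_m\le N$ with $L_{i+1}\ge B^wL_i$ and $m\ge J/(40w)$. Starting from
$(1,4,p_0)$, Proposition \ref{pr:amp} shows by induction that $(L_i,2+2^{i+1},p_1)$ is
admissible. The last step of this induction also gives, with $L=L_m$ and
$x=2^m\ge N^{2\delta}=\Delta^2$,
\begin{equation}\label{eq:last}
\P\big(M_{\lambda+x}(n,3L)\ge\tau L\big)\ge\frac{c_1}L\,\E M_\lambda(n,L)
\qquad\text{for all }n,\lambda .
\end{equation}

We apply this in a window where the mean height does not increase much. For
$0\le i<N^2$, let $b_i$ be the $\lceil\tau L/10\rceil$-th largest value of
$-d(k)=\E X_k$ over $k\in[iL,(i+1)L)$. There is $i\le N^2-3$ with
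\[
b_{i+1}\vee b_{i+2}\le b_i+1 .
\]
Otherwise we could build a chain of at least $N^2/2-2$ steps along which $b$ increases
by more than $1$ each time, contradicting $|b_i|\le N^{1.6}$.

Take $n=iL$ and $\lambda=b_i-C_1\Delta$. By \eqref{eq:Ztyp},
$\E M_\lambda(n,L)\ge\kappa\tau L/20$. So by \eqref{eq:last}, with probability at least
$c$ there are at least $\tau L$ times $k\in[n,n+3L)$ with $Z_k\ge\lambda+x$. Fewer than
$3\tau L/10$ times in this window have $\E X_k>b_i+1$. By \eqref{eq:XZ}, with
probability at least $c$ there are therefore at least $\tau L/2$ times with
\[
X_k-\E X_k\ge x-C_1\Delta-2\ge\Delta^2/2 .
\]
By \eqref{eq:hyp}, the expected number of such times is at most $12L/\Delta^2$. This is
a contradiction for large $N$.

We have shown that $\max_{k\le N^3}\Var X_k>N^{2\delta}$ for all large powers $N$ of
$B$. Given $t$, take the largest such $N$ with $N^3\le t$. Then \eqref{eq:main} follows
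with $\beta=\delta/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rough}]
Let $\tilde h$ be the process started from $\mu$, in the same environment as
$h=h^\rho$. Put
\[
O_t=\max_{|x|\le R}\,|\tilde h_t(x)-\tilde h_t(0)-\rho\cdot x| .
\]
The law of $O_t$ does not depend on $t$. Let $1\le s\le R/(4\ell_0)$ and
$x=(3\ell_0s,0)$. By monotonicity and finite speed of propagation,
$|\tilde h_s(y)-\tilde h_0(0)-h_s(y)|\le O_0+1$ for $y\in\{0,x\}$. Hence
\[
|h_s(x)-h_s(0)-\rho\cdot x|\le O_s+2O_0+2 .
\]
The variables $h_s(0)$ and $h_s(x)$ are independent, so
$\Var h_s(0)\le(3\|O_0\|_2+2)^2$. Maximizing over $s$ and using \eqref{eq:main} gives
$\|O_0\|_2\ge cR^\beta$, which is more than required.
\end{proof}

\appendix
\section{Some a priori estimates}\label{app}

The estimates collected here do not use \eqref{eq:hyp}.

\begin{lemma}\label{le:apriori}
The limit $V(\rho)$ exists and is finite, and
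$|\E h_k^\rho(0)-V(\rho)k|\le C\sqrt k\log^2(k+1)$. For large $n$ and all $k\le n$,
\begin{equation}\label{eq:conc}
\P\big(|h_k^\rho(0)-V(\rho)k|\ge\sqrt n\log^3n\big)\le n^{-20}.
\end{equation}
These bounds are uniform in $\rho$.
\end{lemma}

\begin{proof}
Let $k\le n$. Truncate the variables $\xi$ at $b=\lceil C\log n\rceil$, with $C$ large.
This changes $h_k(y)$ by a non-negative integer of mean at most $Cn^3r^b\le n^{-30}$.
After truncation, resampling one slice $\omega_t$ changes $h_k(y)$ by at most $b+2K$,
by (R1) and (R2). The bounded differences inequality \cite{McD} then shows that the
truncated height deviates from its mean by more than $\frac12\sqrt n\log^2n$ with
probability at most $2e^{-c\log^2n}$. The truncated height is surely within $Cn\log n$
of its mean. Therefore
\begin{gather*}
\P\big(|h_k(y)-\E h_k(y)|\ge\sqrt n\log^2n\big)\le n^{-20},\\
\E\max_{|y|\le\ell_0n}|h_k(y)-\E h_k(y)|\le C\sqrt n\log^2n .
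\end{gather*}

Put $m(k)=\E h_k(0)$. Then $\E h_k(y)-g^\rho(y)-m(k)\in[0,1]$. Comparing $h_k$ with
$g^\rho+m(k)$ and evolving for $l$ more steps, we find
\[
|m(k+l)-m(k)-m(l)|\le\Psi(k+l),\qquad\Psi(n):=C\sqrt n\log^2(n+1).
\]
The theorem of de Bruijn and Erd\H os \cite{dBE} states that if
$m(k+l)\le m(k)+m(l)+\Psi(k+l)$, with $\Psi$ increasing and $\sum_n\Psi(n)/n^2<\infty$,
then $m(k)/k$ converges in $[-\infty,\infty)$. Taking $k=l$ above and summing over
dyadic multiples of $k$ shows that the limit is finite and that
$|m(k)-Vk|\le C\Psi(k)$. The bound \eqref{eq:conc} follows.
\end{proof}

\begin{lemma}\label{le:tube}
Let $\rho$ be regular, with $a$ as in \eqref{eq:regular}. For large $n$, with
probability at least $1-n^{-15}$, every $n$-cut point $(y,s)$ satisfies
\[
|y-(n-s)a|\le Cn^{3/4}\log^3n .
\]
\end{lemma}

\begin{proof}
Let $\eta=\sqrt n\log^3n+1$, and let $\rho'$ be one of the four slopes
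$\rho\pm(n^{-1/4},0)$, $\rho\pm(0,n^{-1/4})$. By \eqref{eq:conc} and a union bound,
with probability at least $1-n^{-15}$ the following hold for all $s<n$, all
$|y|\le\ell_0n$ and all four $\rho'$:
\begin{gather*}
h_n(0)\ge V(\rho)n-\eta,\qquad h_s(y)\le\rho\cdot y+V(\rho)s+\eta,\\
\rho'\cdot y+W(y,s;0,n)\le S_{s,n}g^{\rho'}(0)+1\le V(\rho')(n-s)+\eta .
\end{gather*}
At a cut point, $h_n(0)=h_s(y)+W(y,s;0,n)$. Combining the three inequalities and using
\eqref{eq:regular},
\[
(\rho'-\rho)\cdot y\le\big(V(\rho')-V(\rho)\big)(n-s)+3\eta
\le(\rho'-\rho)\cdot a\,(n-s)+C\sqrt n+3\eta .
\]
Dividing by $n^{-1/4}$ gives the claim.
\end{proof}

\end{document}
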